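\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\def\ZZ{\mathbb{Z}}
\def\Zp{\mathbb{Z}_p}
\def\Qp{\mathbb{Q}_p}
\def\Fp{\mathbb{F}_p}
\def\OO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\bK{\mathbf{K}}
\def\bO{\mathbf{O}}
\def\bN{\mathbf{N}}
\def\Ga{\mathbf{G}_a}
\def\D{\mathbf{D}}
\def\DD{\mathbb{D}}
\def\RG{\mathbf{R\Gamma}}
\def\RH{R\underline{\mathrm{Hom}}}
\def\et{\text{\rm\'et}}
\def\m{(\varphi,\Gamma)}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
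\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Cohomology and Duality for $\m$-modules over Complete Discretely Valued Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a complete discretely valued field of mixed characteristic whose residue field has a finite $p$-basis. We prove a finiteness theorem, an Euler-Poincar\'e formula and a local duality theorem for all $\m$-modules over $K$, \'etale or not. The case of a finite residue field is a theorem of R.~Liu. When the residue field is perfect, we determine the cohomology complex completely. We also obtain duality theorems over higher local fields and for smooth proper rigid spaces over $K$.
\end{abstract}

\tableofcontents

\section*{Introduction}

For a finite extension $K$ of $\Qp$, R.~Liu \cite{Liu} proved that the cohomology of any $\m$-module $D$ over the Robba ring is finite dimensional, has Euler characteristic $-[K:\Qp]\rank D$, and satisfies Tate local duality. Finiteness and duality have since been extended to families \cite{KPX,Bel,Mi,ALM} and to proper rigid spaces over $K$ \cite{KL3,ALM,LNRZ}. These arithmetic results all keep the residue field of $K$ finite. Our purpose is to remove that hypothesis.

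From now on, $K$ is a complete discretely valued field of characteristic $0$, whose residue field $k$ has characteristic $p$ and satisfies
\[
[k:k^p]=p^d<\infty .
\]
This is the natural range for a duality theorem. Without a finite $p$-basis, symbols give nonzero classes in $H^n(K,\Qp(n))$ for every $n$ \cite{BK}, so there is no top degree in which to take a trace.

Let $C$ be a completed algebraic closure of $K$, and $G_K$ the absolute Galois group. By a \emph{$\m$-module over $K$} we mean, as in \cite{KL1}, a vector bundle on the Fargues-Fontaine curve of $C$ with a continuous action of $G_K$. If $k$ is perfect, these are the usual $\m$-modules over the Robba ring of $K$, and their cohomology is that of Herr's complex (see \cite{Ber,FF,KL2,GZ}). By a \emph{generalized $\m$-module} we mean an equivariant perfect complex.

When $k$ is infinite, even $H^1(K,\Qp(1))$ is infinite dimensional over $\Qp$. Following Serre and Kato, we therefore let the residue field vary. A relatively perfect $k$-algebra $R$ lifts canonically to a Banach $K$-algebra $K_R$; if $k$ is perfect, then $K_R=W(R)\otimes_{W(k)}K$. We consider the functors
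\[
\bK(R)=K_R,\qquad \RG(D)(R)=R\Gamma(K_R,D),\qquad
\nu(R)=R\Gamma(R,W\Omega^d_{\log})[1/p]
\]
on a suitable category of such algebras (Section 1.2). The value of $\RG(D)$ at $k$ is the ordinary cohomology complex $R\Gamma(K,D)$.

In the derived category of functors, let $\cP$ be the thick subcategory generated by $\bK$. It is equivalent to the category of perfect complexes over an explicit ring (Proposition \ref{ring}). For $k$ perfect, this is the ring of series $\sum_{n\in\ZZ}a_n\sigma^n$ in the Frobenius $\sigma$, with $a_n\in W(k)[1/p]$ tending to $0$. Our main result is the following.

\begin{theorem}\label{main}
Let $D$ be a generalized $\m$-module over $K$.
\begin{enumerate}
\item[(a)] $\RG(D)$ belongs to $\cP$. Equivalently, it is represented by a bounded complex of direct summands of finite powers of $\bK$.
\item[(b)] For every function $\chi:\cP\to\mathbb{Q}$ which is additive in exact triangles,
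\[
\chi(\RG(D))=-\chi(\bK)\rank D .
\]
\item[(c)] The cup product and a canonical trace map give a perfect pairing
\[
\RG(D)\otimes\RG(D^\vee(d+1))\to\RG(\Qp(d+1))\to\nu[-d-1].
\]
\end{enumerate}
\end{theorem}

If $k$ is finite, we may take $\chi(F)$ to be the Euler characteristic of $F(k)$, and (b) is Liu's formula. If $k$ is perfect, then $\chi$ is unique up to a scalar, and (b) is a dimension formula. If $k$ is imperfect, then $\bK\cong\bK^{p^d}$, and (b) says that every numerical Euler characteristic of $\RG(D)$ vanishes.

For perfect $k$ we can say much more. Let $\breve K$ be the completed maximal unramified extension of $K$. For a $p$-adic representation $U$ of $G_k$, let $\bN(U)$ be the functor sending $R$ to the $p$-adic \'etale cohomology complex $R\Gamma(\Spec R,U)$.

\begin{theorem}\label{perfect}
Suppose $k$ is perfect, and let $D$ be a $\m$-module of rank $r$ over the Robba ring of $K$. Then $U_0=H^0(\breve K,D)$ and $U_1=H^0(\breve K,D^\vee(1))^\vee$ are finite dimensional representations of $G_k$, and there is a (noncanonical) isomorphism
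\[
\RG(D)\cong \bN(U_0)\oplus\bK^{r}[-1]\oplus\bN(U_1)[-1].
\]
In particular, $H^2(K,D)\cong H^1(G_k,U_1)$.
\end{theorem}

Over a higher local field, the duality takes values in $\Qp$. For $d=0$, the next theorem is Liu's duality theorem.

\begin{theorem}\label{higher}
Suppose $k=\mathbb{F}_q((t_1))\cdots((t_d))$. For every generalized $\m$-module $D$, the presentation in Theorem \ref{main}(a) gives the groups $H^i(K,D)$ a canonical topology, and the cup product pairing
\[
H^i(K,D)\times H^{d+2-i}(K,D^\vee(d+1))\to\Qp
\]
identifies the maximal Hausdorff quotient of either group with the continuous dual of the other.
\end{theorem}

Since Theorem \ref{main} allows complexes, it also extends the arithmetic duality of \cite{ALM,LNRZ} for smooth proper rigid spaces to all our fields $K$ (Corollary \ref{rigid}). We do not treat families of $\m$-modules.

For finite coefficients, duality in this style is due to Serre \cite{Se} and B\'egueri \cite{Beg} when $k$ is algebraically closed, and to Kato and Suzuki \cite{Ka86,KS} in general; see also Galet \cite{Ga} for nonconstant coefficients. The theorem of Kato and Suzuki is our main input, and the \'etale case of Theorem \ref{main} is deduced from it by a limit argument.

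Two further steps take us beyond the \'etale case. First, we show that \'etale modules and torsion modules generate everything. The idea of tensoring with an auxiliary module of opposite slope is Liu's \cite[Section 4.1]{Liu}. We choose the auxiliary module to be a modification of a finite image representation, which allows us to recover $D$ as a direct summand, with no dimension count. Second, we prove duality for torsion modules. This would seem to require an explicit reciprocity law, comparing the trace of Kato and Suzuki with the trace on $H^{d+1}(G_K,C(d))$. We show that only one nonvanishing statement is needed, and that it follows from the \'etale case. For $k$ finite, a duality which includes $C$-representations goes back to Fontaine \cite{Fo}.

\section{Preliminaries}

Fix a complete subfield $K_0\subset K$ with uniformizer $p$ and residue field $k$, and put $e=[K:K_0]$. Fix also lifts $t_1,\dots,t_d\in\OO_{K_0}$ of a $p$-basis of $k$. Derived categories are regarded as stable $\infty$-categories. Tensor products of complexes and reductions $F/p$ are derived, and $\langle F\rangle$ is the thick subcategory generated by $F$.

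\subsection{$\m$-modules and slope theory}

The facts in this section can be found in \cite{FF}, \cite{KL1} and \cite[Chapter II]{FS}; for descent of perfect complexes, see \cite{ALB,LNRZ}.

For an affinoid perfectoid space $S$ over $\Qp$, let $X_S$ be its Fargues-Fontaine curve. It has a Cartier divisor $i:S\to X_S$, denoted by $\infty$. The categories $\Perf(X_S)$ satisfy $v$-descent, so they define a category $\Perf(X_Y)$ for any diamond $Y$ over $\Qp$. We put $R\Gamma(Y,D)=R\Hom(\OO,D)$. This is an exact functor of $D$, equipped with cup products.

A generalized $\m$-module over $K$ is an object of $\Perf(X_{\Spd K})$, and a $\m$-module is a vector bundle in this category. Ranks and slopes are computed on $X_C$, with $\deg\OO(\infty)=1$. The notation $D(n)$ always means a Tate twist. We use the following facts.
\begin{enumerate}
\item[(1)] A $\m$-module has a filtration with semistable quotients. A tensor product of semistable modules is semistable, and the slopes add. A bundle on $X_C$ without nonzero sections has only negative slopes.
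\item[(2)] The functor $V\mapsto\D(V)=V\otimes\OO$ identifies $p$-adic representations of $G_K$ with semistable $\m$-modules of slope $0$, which are called \emph{\'etale}. We have $R\Gamma(Y,\D(V))=R\Gamma_v(Y,V)$ for $Y$ over $K$.
\item[(3)] A \emph{$C$-representation} is a finite dimensional $C$-vector space $W$ with a continuous semilinear action of $G_K$, or equivalently a $v$-vector bundle on $\Spd K$. It defines a generalized $\m$-module $i_*W$ of rank $0$, which we call a \emph{torsion module}. We have $R\Gamma(Y,i_*W)=R\Gamma_v(Y,W)$.
\item[(4)] There is an exact sequence
\begin{equation}\label{fund}
0\to\OO(1)\to\OO(\infty)(1)\to i_*C\to0,
\end{equation}
and $H^0(X_C,\OO(\infty)(1))=\varprojlim_{x\mapsto x^p}(1+\mathfrak m_C)$. Write $\delta:i_*C\to\OO(1)[1]$ for the connecting map, and likewise for its twists. By duality for a Cartier divisor,
\[
(i_*W)^\vee(1)=i_*W^\vee[-1].
\]
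Up to sign, the evaluation map is the product $i_*W\otimes i_*W^\vee\to i_*C$ followed by $\delta$.
\end{enumerate}

\subsection{Functors on relatively perfect algebras}

A $k$-algebra $R$ is \emph{relatively perfect} if its relative Frobenius over $k$ is bijective. Every $k$-algebra $B$ maps to a universal relatively perfect algebra $B^{\rm RP}$. The spectrum of $B^{\rm RP}$ is the inverse limit of the Weil restrictions of $\Spec B$ along the powers of the Frobenius of $k$ \cite[Section 1]{Ka86}.

Let $\cC_0$ be the category of algebras $B^{\rm RP}$ with $B$ smooth over $k$. Let $\cC$ be the category of their filtered colimits, of cardinality at most a fixed infinite cardinal $\kappa\geq|k|$. Both categories are closed under $\otimes_k$, and $\cC$ is a full subcategory of $\mathrm{Ind}(\cC_0)$. All these algebras are ind-smooth over $k$.

For $A=\ZZ$ or $\Fp$, let $\cD(A)$ be the derived category of functors from $\cC$ to $A$-modules, with internal Hom $\RH$. A pairing $F\otimes F'\to G$ is \emph{perfect} if $F\to\RH(F',G)$ is an isomorphism. An object is \emph{finitary} if it is the left Kan extension of its restriction to $\cC_0$, that is, if it commutes with the filtered colimits defining $\cC$.

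\begin{lemma}\label{BD}
Let $F$ be a functor to $A$-modules which, as a functor to sets, is represented by $B\in\cC$. Then $\RH(F,-)$ commutes with uniformly bounded below filtered colimits. If $B\in\cC_0$ and $G$ is finitary and bounded below, then $\RH(F,G)$ is finitary, and it restricts to the internal Hom computed on $\cC_0$.
\end{lemma}
\begin{proof}
An $A$-module $M$ has a functorial resolution whose terms are finite sums of modules $A[M^r]$ (Mac Lane, Breen, Deligne; see \cite{Br78} and \cite[Theorem 4.5]{Sc}). Apply it to $F$, and note that $\RH(A[F^r],G)(R)=G(B^{\otimes r}\otimes_kR)$ by Yoneda's lemma. Only finitely many terms contribute to each cohomology group.
\end{proof}

Each $R\in\cC$ has a unique $p$-adically complete flat lift $\OO_{K,R}$ over $\OO_K$, and this lift is functorial, because the cotangent complex of $R/k$ vanishes. Put $K_R=\OO_{K,R}[1/p]$, and define
\[
\Ga(R)=R,\qquad \bO(R)=\OO_{K_0,R},\qquad \bK_0=\bO[1/p],\qquad \bK=K\otimes_{K_0}\bK_0 .
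\]
Define also
\[
\nu_n(R)=R\Gamma_{\et}(\Spec R,W_n\Omega^d_{\log}),\qquad \nu_\infty=R\varprojlim\nu_n,\qquad \nu=\nu_\infty[1/p],
\]
and put $\DD F=\RH(F,\nu)$. The standard triangles $\nu_{n-1}\to\nu_n\to\nu_1$, with first map induced by $p$, give $\nu_\infty/p=\nu_1$.

For a finite $p$-primary $G_K$-module $M$, put
\[
\Psi(M)(R)=R\Gamma_{\et}(\Spec K_R,M).
\]
We write $\Psi_K$ when the field matters. The functors $\Ga$, $\nu_n$ and $\Psi(M)$ are finitary and satisfy \'etale descent. For $\Psi(M)$, this follows from Gabber's affine base change theorem and the Fujiwara-Gabber theorem \cite[Theorem 6.11]{BM}. On $\cC_0$, the functor $\Psi(M)$ is the nearby cycle complex of \cite{KS}.

\begin{theorem}[Kato, Kato-Suzuki]\label{KS}\leavevmode
\begin{enumerate}
\item[(1)] Let $\bar\theta:\Ga\cong\Omega^d\to\nu_1[1]$ be the connecting map of the Cartier sequence $0\to\Omega^d_{\log}\to\Omega^d\to\Omega^d\to0$. Then multiplication followed by $\bar\theta$ is a perfect pairing $\Ga\otimes\Ga\to\nu_1[1]$ in $\cD(\Fp)$.
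\item[(2)] The tame symbol defines maps $\Tr_n:\Psi(\ZZ/p^n(d+1))\to\nu_n[-d-1]$, compatible as $n$ varies.
\item[(3)] For $s\in\ZZ$, the object $\Psi(\Fp(s))$ lies in $\langle\Ga\rangle\subset\cD(\Fp)$, and $\Tr_1$ gives a perfect pairing $\Psi(\Fp(s))\otimes\Psi(\Fp(d+1-s))\to\nu_1[-d-1]$.
\end{enumerate}
\end{theorem}
\begin{proof}
For \'etale sheaves on $\cC_0$, part (1) is the duality of \cite{Ka86} in the form given in \cite{KS}. Parts (2) and (3) are the main results of \cite{KS} for the scheme $\Spec\OO_K$; the first assertion of (3) comes from the Bloch-Kato filtration established there.

Passing from a complex of sheaves to its presheaf of derived sections is fully faithful and preserves $\RH$. So the statements hold for functors on $\cC_0$. They extend to $\cC$ by Kan extension and Lemma \ref{BD}.
\end{proof}

\section{Cohomology of $\m$-modules}

\subsection{Construction of cohomology}

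For a generalized $\m$-module $D$, define $\RG(D)\in\cD(\ZZ)$ by
\[
\RG(D)(R)=R\Gamma(\Spd(K_R,\OO_{K,R}),D).
\]
We need two descriptions of this functor. Both respect cup products.

Let $T$ be a stable lattice in a $p$-adic representation $V$, and put $\Psi(T)=R\varprojlim\Psi(T/p^n)$. The diamond $\Spd(K_R,\OO_{K,R})$ is quasicompact and quasiseparated. It has the same cohomology as $\Spec K_R$ with coefficients in a finite Galois module, by Huber's affinoid comparison theorem (for rings not of finite type, use \cite[Section 6]{BM}). Hence
\begin{equation}\label{etcomp}
\RG(\D(V))=\Psi(T)[1/p].
\end{equation}
We also write $\RG(V)$ for this object.

Next, $K_R\widehat\otimes_KC$ is perfectoid. Indeed, if $\varpi\in C$ is a $p$-th root of a uniformizer of $K$, then the Frobenius $R\otimes_k\OO_C/\varpi\to R\otimes_k\OO_C/\varpi^p$ is bijective, because $R$ is relatively perfect. By descent along this $G_K$-cover, we obtain for every $C$-representation $W$
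\begin{equation}\label{torcomp}
\RG(i_*W)(R)=R\Gamma_{\rm cont}(G_K,W\widehat\otimes_KK_R).
\end{equation}

\subsection{The category $\cP$}

Choose a Frobenius lift $\sigma$ on $\OO_{K_0}$. It extends uniquely to a Frobenius lift on $\bO$. By relative perfectness, the map
\begin{equation}\label{cuntz}
\bO^{p^d}\to\bO,\qquad (x_\alpha)\mapsto\sum_{\alpha\in\{0,\dots,p-1\}^d}t^\alpha\sigma(x_\alpha)
\end{equation}
is an isomorphism. Let $\psi:\bO\to\bO$ be the component of its inverse with index $0$. If $k$ is perfect, then $\psi=\sigma^{-1}$.

The functor $\Ga$ is represented by $k[x]^{\rm RP}$. A lift of $x$ gives a set-theoretic section of $\bO\to\Ga$, so $p$-adic expansion identifies $\bO$ with $\Ga^{\mathbb N}$ as a functor to sets. Thus $\bO$ is representable in $\cC$. By Lemma \ref{BD}, for $F\in\langle\bO\rangle$ and $G$ bounded below,
\begin{equation}\label{invert}
\RH(F[1/p],G[1/p])=\RH(F,G)[1/p].
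\end{equation}

\begin{proposition}\label{ring}
The complex $R\Hom(\bO,\bO)$ is a ring $\Lambda$ placed in degree $0$. This ring is $p$-adically complete, $p$-torsion free, and topologically generated by $\OO_{K_0}$, $\sigma$ and $\psi$. The categories $\langle\Ga\rangle\subset\cD(\Fp)$, $\langle\bO\rangle$ and $\cP$ are equivalent to the categories of perfect complexes of right modules over $\Lambda/p$, $\Lambda$ and $\Lambda[1/p]$ respectively.
\end{proposition}
\begin{proof}
Write $\Spec k[x]^{\rm RP}=\varprojlim V_m$, where the Weil restrictions $V_m$ are vector groups. By the proof of Lemma \ref{BD}, $R\Hom_{\Fp}(\Ga,\Ga)$ is computed by a $k$-linear complex whose terms are finite sums of rings of functions on powers of $\varprojlim V_m$.

Extend scalars to the perfect closure of $k$. Then $\varprojlim V_m$ becomes a perfect scheme, so it is the inverse limit of the perfections of the $V_m$. By Breen's theorem \cite{Br81}, $\mathrm{Ext}^j_{\Fp}(\Ga,\Ga)=0$ for $j>0$ on the perfect site. Passing to the limit, we see that our complex has cohomology only in degree $0$. That cohomology is $\varinjlim\Hom(V_m,\Ga)$, the group of additive polynomials in the coordinates of the $V_m$. These coordinates are obtained by iterating the maps $x\mapsto\psi(t^{-\alpha}x)$. Hence $\End(\Ga)$ is generated by $k$, $\sigma$ and $\psi$.

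The complex $R\Hom(\bO,\bO)$ is derived $p$-complete, with reduction $R\Hom_{\Fp}(\Ga,\Ga)$. This proves the assertions on $\Lambda$. By (\ref{invert}), $R\Hom(\bK_0,\bK_0)=\Lambda[1/p]$. The equivalences follow by Morita theory.
\end{proof}

Thus each object of $\cP=\langle\bK_0\rangle$ is represented by a bounded complex of direct summands of finite powers of $\bK_0$. This complex is unique up to homotopy equivalence.

\begin{lemma}\label{lift}
If $F\in\cD(\ZZ)$ is derived $p$-complete and $F/p$ lies in $\langle\Ga\rangle\subset\cD(\Fp)$, then $F\in\langle\bO\rangle$.
\end{lemma}
\begin{proof}
The complex $P=R\Hom(\bO,F)$ is derived $p$-complete. Its reduction $P/p=R\Hom_{\Fp}(\Ga,F/p)$ is represented by finite projective $\Lambda/p$-modules in some range of degrees $[a,b]$. By Nakayama's lemma, $P$ has no cohomology above degree $b$, so $H^b(P)\to H^b(P/p)$ is surjective.

Since idempotents lift, the term of degree $b$ has the form $Q/p$, with $Q$ finite projective over $\Lambda$. The map $(Q/p)[-b]\to P/p$ then lifts to $Q[-b]\to P$, and the reduction of the cone is represented in degrees $[a,b-1]$. By induction, $P$ is perfect. Finally, $P\otimes_\Lambda\bO\to F$ is a map of derived $p$-complete objects which is an isomorphism modulo $p$.
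\end{proof}

\begin{lemma}\label{selfdual}
We have $\Hom(\bK,\nu[j])=0$ for $j\neq1$, and $\Hom(\bK,\nu[1])$ is one-dimensional over $K$. For every nonzero $\theta:\bK\to\nu[1]$, multiplication followed by $\theta$ is a perfect pairing $\bK\otimes\bK\to\nu[1]$.
\end{lemma}
\begin{proof}
The object $F=\RH(\bO,\nu_\infty[1])$ is derived $p$-complete, and $F/p\cong\Ga$ by Theorem \ref{KS}(1). So $F(k)$ is concentrated in degree $0$, and $\bar\theta$ lifts to a map $\theta_0:\bO\to\nu_\infty[1]$. The induced map $\bO\to F$ is an isomorphism modulo $p$, hence an isomorphism.

By (\ref{invert}), $\theta_0\circ\Tr_{K/K_0}$ induces an isomorphism $\bK\cong(\DD\bK)[1]$. Evaluate it at $k$. This gives the vanishing, and shows that each $\theta$ is obtained from $\theta_0\circ\Tr_{K/K_0}$ through multiplication by a unique element of $K$.
\end{proof}

In particular, $\DD$ is a duality on $\cP$.

\subsection{Cohomology of \'etale $\m$-modules}

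\begin{lemma}\label{modp}
For every finite $\Fp[G_K]$-module $M$, we have $\Psi(M)\in\langle\Ga\rangle$, and the pairing $\Psi(M)\otimes\Psi(M^\vee(d+1))\to\nu_1[-d-1]$ is perfect.
\end{lemma}
\begin{proof}
Both assertions pass to extensions and direct summands. Let $L/K$ correspond to a Sylow $p$-subgroup of the image of $G_K$ in $\mathrm{GL}(M)$. Then $[L:K]$ is prime to $p$. So $M$ is a direct summand of $\Ind_L^KM$, which is a successive extension of copies of $\Ind_L^K\Fp$. We may therefore assume $M=\Ind_L^K\Fp$.

The residue field $l$ of $L$ is separable over $k$. Let $f:\Spec l\to\Spec k$ be the natural map, so that $(f_*F)(R)=F(R\otimes_kl)$. Since $K_R\otimes_KL=L_{R\otimes_kl}$, we have $\Psi_K(M(s))=f_*\Psi_L(\Fp(s))$. This lies in $\langle\Ga\rangle$, because $f_*\Ga\cong\Ga^{[l:k]}$.

As $f$ is finite \'etale, $\RH(f_*F,\nu_1)=f_*\RH(F,\nu_1)$ for complexes of \'etale sheaves $F$. Under this identification, corestriction followed by the trace of $K$ corresponds to a map
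\[
\tau:\Psi_L(\Fp(d+1))\to\nu_1[-d-1].
\]
The duality map for $M$ is $f_*$ of the duality map defined by $\tau$. By Theorem \ref{KS}(3) for $L$, maps such as $\tau$ form the group $H^0(L,\Fp)=\Fp$, generated by the trace of $L$. Moreover $\tau\neq0$, since restriction followed by corestriction is multiplication by $[L:K]$. So $\tau$ is a unit multiple of the trace of $L$, and the pairing is perfect.
\end{proof}

The maps $\Tr_n$ lift to a map $\Psi(\Zp(d+1))\to\nu_\infty[-d-1]$. The lift is unique, because $\Hom(\Psi(\Zp(d+1)),\nu_n[-d-2])=0$ by Theorem \ref{KS}(3) and induction on $n$. Inverting $p$, we get the trace map
\[
\Tr:\RG(\Qp(d+1))\to\nu[-d-1].
\]
Together with the cup product, it defines a natural transformation of exact functors on generalized $\m$-modules,
\[
a_D:\RG(D)\to\DD\bigl(\RG(D^\vee(d+1))\bigr)[-d-1].
\]

\begin{proposition}\label{etale}
Let $T$ be a stable lattice in a $p$-adic representation $V$. Then $\Psi(T)\in\langle\bO\rangle$, we have $\RG(V)\in\cP$, and $a_{\D(V)}$ is an isomorphism.
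\end{proposition}
\begin{proof}
The object $\Psi(T)$ is derived $p$-complete, with reduction $\Psi(T/p)$. So the first two claims follow from Lemmas \ref{modp} and \ref{lift} and from (\ref{etcomp}). The map
\[
\Psi(T)\to\RH(\Psi(T^\vee(d+1)),\nu_\infty)[-d-1]
\]
has derived $p$-complete source and target, and is an isomorphism modulo $p$ by Lemma \ref{modp}. Now invert $p$, using (\ref{invert}).
\end{proof}

\section{Generalized $\m$-modules}

\subsection{Generation by \'etale and torsion modules}

Call an inclusion $D'\subset D$ of $\m$-modules \emph{elementary} if its cokernel has the form $i_*W$. Tensoring with a $\m$-module preserves elementary inclusions. Call two $\m$-modules \emph{linked} if they are joined by a finite chain of elementary inclusions, in either direction.

\begin{lemma}\label{link}
Let $D$ be a semistable $\m$-module. There is a representation $U$ of $G_K$, having $\Qp$ as a direct summand, such that $D\otimes U$ is linked to an \'etale module. If $k$ is infinite, we can take $U$ to be trivial.
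\end{lemma}
\begin{proof}
Since $D\subset D(\infty)$ is elementary, we may assume that the slope of $D$ is $a/h$, with $a\geq0$ and $h\geq1$. Choose a finite extension $L/K$ containing elements $x_1,\dots,x_h$ which are linearly independent over $\Qp$. If $k$ is infinite, take $L=K$. Define a $\m$-module over $L$ by
\[
E_L=\ker\bigl((x_1,\dots,x_h):\OO^h\to i_*C\bigr).
\]
This is the familiar modification attached to a point of Drinfeld's half space. It has rank $h$ and degree $-1$. It has no nonzero sections on $X_C$, by the choice of the $x_j$. So each of its Harder-Narasimhan quotients has degree at most $-1$, and there is only one of them. Thus $E_L$ is semistable of slope $-1/h$.

Put $E=\Ind_L^KE_L$ and $U'=\Ind_L^K\Qp^h$. Then $E$ is semistable of slope $-1/h$, and $E\subset\D(U')$ is elementary. So $D\otimes E^{\otimes a}$ is \'etale. Replacing the factors $E$ by $\D(U')$ one at a time links it to $D\otimes U'^{\otimes a}$. Take $U=U'^{\otimes a}$.
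\end{proof}

\begin{lemma}\label{coh}
A generalized $\m$-module $D$ is a successive extension of shifts of semistable $\m$-modules and torsion modules.
\end{lemma}
\begin{proof}
We describe $D$ by a descent datum on the spaces $S_n=\mathrm{Spa}\,C\times G_K^n$. The standard affinoid charts of $X_C$ have coordinate rings $B_I$ which are principal ideal domains. The corresponding ring for $X_{S_n}$ is the ring of continuous maps $G_K^n\to B_I$. It is torsion free over $B_I$, hence flat, for each of the projections $S_n\to S_0$.

Consequently the truncations of $D|_{X_C}$ inherit descent data, and we may assume that $D|_{X_C}$ is a coherent sheaf. Its torsion subsheaf also inherits a descent datum: after pullback, it consists exactly of the sections killed by a nonzerodivisor. The quotient is a vector bundle, to which we apply the slope filtration.

The support of the torsion subsheaf is a finite $G_K$-stable set of closed points. If $k$ is perfect, the only closed point with finite orbit is $\infty$ \cite[Section 10.1]{FF}. In general we apply this fact to the completion of $K(t_1^{1/p^\infty},\dots,t_d^{1/p^\infty})$, which is discretely valued with perfect residue field. So the torsion subsheaf is killed by a power of the ideal of $\infty$. The kernels of the powers of this ideal filter it, with quotients of the form $i_*W$.
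\end{proof}

\begin{corollary}\label{gen}
The \'etale modules and the torsion modules generate $\Perf(X_{\Spd K})$ as a thick subcategory. \qed
\end{corollary}

\subsection{Cohomology of torsion modules}

The next proposition is proved by the method of Tate \cite{Ta} and Hyodo \cite{Hy}, who treated the representations $C(n)$.

\begin{proposition}\label{sen}
Let $W$ be a $C$-representation. The spaces $H^j(G_K,W)$ are finite dimensional over $K$ and vanish for $j>d+1$. The alternating sum of their dimensions is $0$. The space $H^{d+1}(G_K,C(d))$ is one-dimensional, and the cup product
\[
H^j(G_K,W)\times H^{d+1-j}(G_K,W^\vee(d))\to H^{d+1}(G_K,C(d))
\]
is a perfect pairing of $K$-vector spaces.
\end{proposition}
\begin{proof}
We first reduce to $K=K_0$. For the Euler characteristic, use Shapiro's lemma. For the other claims, note that $W$ is a direct summand of the restriction of $W_0=\Ind_K^{K_0}W$. For any $C$-representation $W_0$ of $G_{K_0}$, Galois descent gives $H^j(G_K,W_0)=H^j(G_{K_0},W_0)\otimes_{K_0}K$, compatibly with cup products.

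So let $K=K_0$. For $m\geq1$, put $K_m=K(\mu_{p^m},t_1^{1/p^m},\dots,t_d^{1/p^m})$, and let $K_\infty$ be the union of these fields. Then
\[
\Gamma=\Gal(K_\infty/K)=N\rtimes\Zp^\times,\qquad N=\Zp(1)^d,
\]
and $\widehat K_\infty$ is perfectoid. By Brinon's theorem \cite{Bri}, $W=U\otimes_{K_n}C$ for some $n$ and some finite dimensional $K_n$-vector space $U$ with a continuous semilinear action of $\Gamma$. Regard $U$ as a $K$-linear representation. The diagonal idempotent of $K_n\otimes_KK_n$ makes $W$ a direct summand of $U\otimes_KC$.

We claim that for every finite dimensional continuous $K$-linear representation $U$ of $\Gamma$, and for $m$ large,
\begin{equation}\label{decomp}
R\Gamma(\Gamma,U\otimes_KK_m)\cong R\Gamma(\Gamma,U\otimes_K\widehat K_\infty)\cong R\Gamma(G_K,U\otimes_KC).
\end{equation}
The second isomorphism is almost purity.

For the first, let $F$ be the completion of $K(\mu_{p^\infty})$. It is obtained from the completed cyclotomic extension of $\Qp$ by applying $K\widehat\otimes_{\Qp}-$. For $m$ large, Tate's normalized trace therefore gives an equivariant $K(\mu_{p^m})$-linear decomposition $F=K(\mu_{p^m})\oplus F'_m$. If $\gamma_0$ generates $1+p^m\Zp$, then $\gamma_0-1$ is invertible on $F'_m$, with inverse bounded independently of $m$ \cite[Section 3.1]{Ta}.

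The field $\widehat K_\infty$ is the completed orthogonal sum of the lines $Ft^\alpha$, for $\alpha\in(\ZZ[1/p]\cap[0,1))^d$. So we have a $\Gamma$-stable decomposition
\[
\widehat K_\infty=K_m\oplus Y_0\oplus Y_1\oplus\dots\oplus Y_d .
\]
Here $Y_0$ is the sum of the $F'_mt^\alpha$ with $p^m\alpha\in\ZZ^d$. For $j\geq1$, $Y_j$ is the completed sum of those $Ft^\alpha$ for which $j$ is the first index with $p^m\alpha_j\notin\ZZ$.

Let $j\geq1$, and let $\gamma_j$ be the $j$-th basis element of $p^mN$. It acts on each line in $Y_j$ by a nontrivial root of unity of $p$-power order. So $(\gamma_j-1)^{-1}$ has norm at most $|p|^{-1/(p-1)}$ on $Y_j$. On $U$, the operator $\gamma_j$ tends to $1$ as $m\to\infty$. Hence $\gamma_j-1$ is invertible on $U\otimes Y_j$ for $m$ large, and $R\Gamma(p^mN,U\otimes Y_j)=0$.

The group $p^mN$ acts trivially on $Y_0$, so the Koszul complex gives
\[
H^q(p^mN,U\otimes Y_0)=H^q(p^mN,U)\otimes Y_0 .
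\]
As $m$ grows, the spaces $H^q(p^mN,U)$ have bounded dimension and injective restriction maps. So they stabilize to a continuous representation of $\Zp^\times$, on which $\gamma_0$ tends to $1$. Hence $\gamma_0-1$ is invertible on $H^q(p^mN,U\otimes Y_0)$ for $m$ large.

Thus every $U\otimes Y_j$ has vanishing cohomology for the open normal subgroup $p^mN\rtimes(1+p^m\Zp)$, and therefore for $\Gamma$. This proves (\ref{decomp}).

The group $\Gamma$ is a compact $p$-adic Lie group of dimension $d+1$. The determinant of its adjoint representation is the $d$-th power of the cyclotomic character. By Lazard's theory \cite{La}, the spaces $H^j(\Gamma,U\otimes K_m)$ are finite dimensional and vanish for $j>d+1$. Moreover they are dual to $H^{d+1-j}(\Gamma,U^\vee\otimes K_m(d))$, under the cup product followed by the field trace
\[
H^{d+1}(\Gamma,K_m(d))\to H^{d+1}(\Gamma,K(d))\cong K .
\]
The last map is an isomorphism, being dual to $K\to H^0(\Gamma,K_m)$. By (\ref{decomp}), finiteness and duality hold for $U\otimes_KC$, hence for its summand $W$.

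Applying the idempotent to (\ref{decomp}) gives $R\Gamma(G_K,W)=R\Gamma(\Gamma,U\otimes_{K_n}K_m)$. Its Euler characteristic is $0$, by the Hochschild-Serre spectral sequence for the one-dimensional quotient $\Zp^\times$ of $\Gamma$.
\end{proof}

\begin{theorem}\label{torsion}
For every $C$-representation $W$, we have
\begin{equation}\label{split}
\RG(i_*W)\cong R\Gamma(G_K,W)\otimes_K\bK\cong\bigoplus_jH^j(G_K,W)\otimes_K\bK[-j].
\end{equation}
This object lies in $\cP$, and $a_{i_*W}$ is an isomorphism.
\end{theorem}
\begin{proof}
The continuous cochain complex of $W$ is a complex of $K$-Banach spaces with finite dimensional cohomology. It is therefore strict, and its cohomology commutes with $\widehat\otimes_KK_R$. With (\ref{torcomp}), this proves (\ref{split}). The cup products are the $\bK$-bilinear extensions of those in Proposition \ref{sen}.

By fact (4) of Section 1.1, it remains to prove that the pairing
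\[
\RG(i_*W)\otimes\RG(i_*W^\vee(d))\to\RG(i_*C(d))\xrightarrow{\ \Tr\circ\delta\ }\nu[-d]
\]
is perfect. Decompose $\RG(i_*C(d))$ as in (\ref{split}). By Lemma \ref{selfdual}, $\Tr\circ\delta$ vanishes on the summands with $j\neq d+1$. On the remaining summand, it is a shift of a map $\theta:\bK\to\nu[1]$. So our pairing is obtained from the perfect pairings of Proposition \ref{sen} by extending scalars to $\bK$ and applying $\theta$. By Lemma \ref{selfdual}, it is enough to show that $\Tr\circ\delta\neq0$.

Let $c\in H^1(K,\Qp(1))$ be the composite $\OO\to i_*C\xrightarrow{\delta}\OO(1)[1]$. If $c$ were zero, then by (\ref{fund}) the element $1\in C$ would lift to
\[
H^0(K,\OO(\infty)(1))=\varprojlim_{x\mapsto x^p}(1+\mathfrak m_K).
\]
This group is trivial, because $K$ is discretely valued. Hence $c\neq0$.

By Proposition \ref{etale} for $\Qp(1)$, evaluated at $k$, the map
\[
H^1(K,\Qp(1))\to\Hom(\RG(\Qp(d)),\nu[-d]),\qquad x\mapsto\Tr(x\cup-)
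\]
is bijective. So $\Tr(c\cup-)\neq0$. But this map factors through $\Tr\circ\delta$, by the definition of $c$. Therefore $\Tr\circ\delta\neq0$.
\end{proof}

\section{Main Theorems}

\subsection{Finiteness and the Euler-Poincar\'e formula}

\begin{lemma}\label{pid}
If $k$ is perfect, then $\Lambda/p$ and $\Lambda[1/p]$ are left and right principal ideal domains.
\end{lemma}
\begin{proof}
The ring $\Lambda/p$ is the twisted Laurent polynomial ring $k[\sigma^{\pm1}]$. It is a left and right Euclidean domain, if the degree of an element is the difference between its largest and smallest exponents.

For nonzero $f\in\Lambda[1/p]$, let $\deg f$ be the degree of the reduction of $p^vf$, where $p^vf\in\Lambda\setminus p\Lambda$. Successive division modulo $p$ shows that any element can be divided by $f$, on either side, with remainder in $\bigoplus_{0\leq j<\deg f}K_0\sigma^j$. So the domain $\Lambda[1/p]$ is also Euclidean on both sides.
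\end{proof}

For $k$ perfect, finite projective modules over $\Lambda/p$, $\Lambda$ and $\Lambda[1/p]$ are therefore free. The rank defines an additive function $\dim$ on each of the three categories in Proposition \ref{ring}. It is preserved by reduction modulo $p$ and by inverting $p$. We have $\dim\bK=e$, and every additive function on $\cP$ is a multiple of $\dim$.

\begin{lemma}\label{K0}
If $k$ is imperfect, then every additive function $\chi:\cP\to\mathbb Q$ vanishes on $F[1/p]$ for all $F\in\langle\bO\rangle$.
\end{lemma}
\begin{proof}
By (\ref{cuntz}), $\chi(\bK_0)=0$. Since $\Lambda$ is $p$-adically complete, $\langle\bO\rangle$ and $\langle\Ga\rangle$ have the same Grothendieck group. So it suffices to show that the class of a direct summand $Q$ of $\Ga^n$ is a multiple of the class of $\Ga$.

Write $Q$ as the kernel of an idempotent. By the proof of Proposition \ref{ring}, this idempotent comes from a homomorphism $v$ of algebraic groups, from the vector group $V=V_m^n$ to affine $n$-space. Here $V(R)=R^n$ for $R\in\cC$. Let $H$ be the largest smooth subgroup of $\ker v$. The algebras in $\cC$ are geometrically reduced, so $H(R)=Q(R)$.

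The quotient $V/H$ is split unipotent, commutative and killed by $p$. Hence it is a vector group \cite[Appendix B.1]{CGP}. The map $V\to V/H$ is a smooth $H$-torsor, and $H^1_{\et}(\Spec R,Q)=0$ because $Q$ is a summand of $\Ga^n$. So $0\to Q\to V\to V/H\to0$ is an exact sequence of functors on $\cC$. Its last two terms are powers of $\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
Part (a) follows from Corollary \ref{gen}, Proposition \ref{etale} and Theorem \ref{torsion}. Its second formulation follows from Proposition \ref{ring}.

Formula (b) holds for torsion modules, by (\ref{split}) and Proposition \ref{sen}. If $k$ is infinite and $D$ is semistable, then some nonzero power $D^{\oplus n}$ is linked to an \'etale module, by Lemma \ref{link}. Together with Lemma \ref{coh}, this reduces (b) to the \'etale case whenever $k$ is infinite. If $k$ is imperfect, both sides then vanish by Proposition \ref{etale} and Lemma \ref{K0}.

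Suppose $k$ is perfect. We must show that $\dim\RG(D)=-e\rank D$. Let $k'/k$ be a perfect field extension of cardinality at most $\kappa$, and let $K'=K_{k'}$. Restricting functors to $k'$-algebras carries $\Ga$, $\bK_0$, $\Psi(M)$ and $\RG(D)$ to the corresponding objects for $K'$. So it preserves $\dim$. We may thus assume that $k$ is algebraically closed, and then that $D$ is \'etale. Reducing a lattice modulo $p$, we are left with the formula
\[
\dim\Psi(M)=-e\dim_{\Fp}M
\]
for finite $\Fp[G_K]$-modules $M$.

Since $\Psi_K(M)=\Psi_{K_0}(\Ind_K^{K_0}M)$, we may assume $K=K_0$. By additivity, we may assume $M$ irreducible. Then wild inertia acts trivially, so the action factors through $\Gal(K(p^{1/n})/K)$ for some $n$ prime to $p$. Hence $M$ comes from a Galois module over $K''=W(\mathbb F_q)[1/p]$, where $q$ is a power of $p$ with $n\mid q-1$.

By the invariance of $\dim$, we may replace $K$ by $K''$. Represent $\Psi(M)$ by a bounded complex of powers of $\Ga$, and evaluate at $\mathbb F_q$. We get
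\[
[K'':\Qp]\dim\Psi(M)=\sum_j(-1)^j\dim_{\Fp}H^j(K'',M)=-[K'':\Qp]\dim_{\Fp}M,
\]
by Tate's classical formula.
\end{proof}

\subsection{Local duality theorem}

\begin{proof}[Proof of Theorem \ref{main}(c)]
The objects $D$ for which $a_D$ is an isomorphism form a thick subcategory. It contains the \'etale modules by Proposition \ref{etale}, and the torsion modules by Theorem \ref{torsion}. By Corollary \ref{gen}, it contains every $D$.
\end{proof}

\begin{corollary}\label{rigid}
Let $Z$ be a smooth proper rigid space over $K$, of pure dimension $n$. Let $D\in\Perf(X_Z)$; for example, $D$ may come from any pro-\'etale $\Qp$-local system. Then the functor $\RG(Z,D):R\mapsto R\Gamma(Z_{K_R},D)$ lies in $\cP$, and there is a perfect pairing
\[
\RG(Z,D)\otimes\RG(Z,D^\vee(n+d+1))\to\nu[-2n-d-1].
\]
\end{corollary}
\begin{proof}
For a smooth proper map $f$ of relative dimension $n$, over any base diamond, $Rf_*$ preserves perfect complexes on the Fargues-Fontaine curve, and $(Rf_*D)^\vee\cong Rf_*(D^\vee(n))[2n]$ (see \cite[Section 1.3]{LNRZ}, and also \cite{ALM}). Apply this to $f:Z\to\Spd K$. The Leray isomorphism on the $v$-site gives $\RG(Z,D)=\RG(Rf_*D)$. Now apply Theorem \ref{main} to $Rf_*D$.
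\end{proof}

\subsection{Perfect residue fields}

For a stable lattice $T$ in a representation $U$ of $G_k$, we have by definition
\[
\bN(U)(R)=\bigl(R\varprojlim R\Gamma_{\et}(\Spec R,T/p^n)\bigr)[1/p].
\]
In particular, $\nu=\bN(\Qp)$ when $k$ is perfect.

\begin{proof}[Proof of Theorem \ref{perfect}]
Over a left and right principal ideal domain, a perfect complex is the sum of its shifted cohomology modules, and a finitely generated module is a sum of cyclic modules \cite[Chapter 3]{Ja}. By Lemma \ref{pid}, every object of $\cP$ is thus a finite sum of shifts of $\bK_0$ and of complexes $[\bK_0\xrightarrow{f}\bK_0]$, with $f\in\Lambda\setminus p\Lambda$.

Modulo $p$, such an $f$ is a separable additive polynomial, up to a power of $\sigma$. By induction on $n$, the map $f$ is surjective on the \'etale sheaf $\bO/p^n$, and its kernel is $T/p^n$ for a lattice $T$ in a representation $U$ of $G_k$. So the complex of $f$, placed in degrees $0$ and $1$, is $\bN(U)$. We have $\DD\bN(U)=\bN(U^\vee)$. Indeed, by (\ref{invert}) and reduction modulo $p$, this comes down to duality for locally constant sheaves of $\Fp$-vector spaces.

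By Theorem \ref{main}(a) and (c) and Lemma \ref{selfdual}, we can therefore write
\begin{align*}
\RG(D)&\cong\bigoplus_j\bigl(\bK_0^{m_j}[-j]\oplus\bN(U_j)[-j]\bigr),\\
\RG(D^\vee(1))&\cong\bigoplus_j\bigl(\bK_0^{m_j}[j-2]\oplus\bN(U_j^\vee)[j-1]\bigr),
\end{align*}
for some integers $m_j\geq0$ and some representations $U_j$. Evaluate at $\bar k$. Then $\bN(U)(\bar k)=U$, while $\bK_0(\bar k)$ has infinite dimension over $\Qp$.

For every $\m$-module $E$, the complex $R\Gamma(\breve K,E)$ vanishes in negative degrees, and $H^0(\breve K,E)$ is finite dimensional. To see the second claim, we may assume $E$ semistable. Linked modules agree away from $\infty$. So by Lemma \ref{link}, $H^0(\breve K,E)$ embeds in the finite dimensional space $(V\otimes B_{\rm cris}^{\varphi=1})^{G_{\breve K}}$ for some $p$-adic representation $V$.

Taking $E=D$ gives $m_j=0$ for $j\leq0$ and $U_j=0$ for $j<0$. Taking $E=D^\vee(1)$ gives $m_j=0$ for $j\geq2$ and $U_j=0$ for $j>1$. The cohomology in degree $0$ now identifies $U_0$ and $U_1$ with the representations in the statement. Finally, each $\bN(U_j)$ has dimension $0$, so $m_1=er$ by Theorem \ref{main}(b).
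\end{proof}

\subsection{Higher local fields}

\begin{proof}[Proof of Theorem \ref{higher}]
By Kato \cite{Ka80}, there are compatible isomorphisms $H^1_{\et}(k,W_n\Omega^d_{\log})\cong\ZZ/p^n$. They give a map $\rho:H^1(\nu(k))\to\Qp$. The pairing of the theorem is the cup product followed by $\rho\circ\Tr$.

For $F\in\cP$, put $F'=(\DD F)[1]$. Then $\rho$ defines pairings
\[
H^j(F(k))\times H^{-j}(F'(k))\to\Qp,
\]
which are natural in $F$. For $F=\RG(D)$, Theorem \ref{main}(c) gives $F'=\RG(D^\vee(d+1))[d+2]$, and these are the pairings in question.

For $F=\bK_0$, the pairing is $(x,y)\mapsto\rho\theta_0(xy)$ on $K_0$, with $\theta_0$ as in the proof of Lemma \ref{selfdual}. The map $\rho\theta_0:\OO_{K_0}\to\Zp$ lifts the surjective residue map $k\cong\Omega^d_k\to H^1_{\et}(k,\Omega^d_{\log})=\Fp$. It is therefore nonzero. Since $K_0$ is a field, the pairing is nondegenerate.

It follows that $Q(k)\times Q'(k)\to\Qp$ is nondegenerate on both sides, for every direct summand $Q$ of a power of $\bK_0$. Give $Q(k)$ the weak topology defined by $Q'(k)$. Every morphism between such summands has an adjoint, and so is continuous.

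Now represent $F$ by a bounded complex of such summands $Q^j$, and give $H^j(F(k))$ the subquotient topology. This does not depend on the complex, which is unique up to homotopy equivalence. The object $F'$ is represented by the adjoint complex of the $(Q^j)'$. By naturality with respect to naive truncations, the pairing on cohomology is induced, up to sign, by the pairings on the terms.

Let $B\subset Z\subset Q^j(k)$ and $B'\subset Z'\subset(Q^j)'(k)$ be the coboundaries and cocycles. Nondegeneracy gives $Z'=B^\perp$ and $Z=B'^\perp$. For a weak topology, a continuous functional on a subspace extends to the whole space, and the double orthogonal of a subspace is its closure. Hence the continuous dual of $Z/B$ is
\[
B^\perp/Z^\perp=Z'/\overline{B'},
\]
which is the maximal Hausdorff quotient of $Z'/B'$. The same argument applies with the two sides exchanged.
\end{proof}

\begin{thebibliography}{LNRZ}

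\bibitem[ALB]{ALB} J. Ansch\"utz and A.-C. Le Bras, A Fourier transform for Banach-Colmez spaces, \emph{J. Eur. Math. Soc.} 27 (2025).

\bibitem[ALM]{ALM} J. Ansch\"utz, A.-C. Le Bras and L. Mann, A 6-functor formalism for solid quasi-coherent sheaves on the Fargues-Fontaine curve, arXiv:2412.20968.

\bibitem[Beg]{Beg} L. B\'egueri, Dualit\'e sur un corps local \`a corps r\'esiduel alg\'ebriquement clos, \emph{M\'em. Soc. Math. France} 4 (1980).

\bibitem[Bel]{Bel} R. Bellovin, Cohomology of $\m$-modules over pseudorigid spaces, arXiv:2102.04820.

\bibitem[Ber]{Ber} L. Berger, Construction de $\m$-modules: repr\'esentations $p$-adiques et $B$-paires, \emph{Algebra Number Theory} 2 (2008).

\bibitem[BM]{BM} B. Bhatt and A. Mathew, The arc-topology, \emph{Duke Math. J.} 170 (2021).

\bibitem[BK]{BK} S. Bloch and K. Kato, $p$-adic \'etale cohomology, \emph{Publ. Math. IH\'ES} 63 (1986).

\bibitem[Br78]{Br78} L. Breen, Extensions du groupe additif, \emph{Publ. Math. IH\'ES} 48 (1978).

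\bibitem[Br81]{Br81} L. Breen, Extensions du groupe additif sur le site parfait, in \emph{Surfaces alg\'ebriques}, Lecture Notes in Math. 868, 1981.

\bibitem[Bri]{Bri} O. Brinon, Une g\'en\'eralisation de la th\'eorie de Sen, \emph{Math. Ann.} 327 (2003).

\bibitem[CGP]{CGP} B. Conrad, O. Gabber and G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[FF]{FF} L. Fargues and J.-M. Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, \emph{Ast\'erisque} 406 (2018).

\bibitem[FS]{FS} L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.

\bibitem[Fo]{Fo} J.-M. Fontaine, Presque $C_p$-repr\'esentations, \emph{Doc. Math.}, Extra Volume Kato (2003).

\bibitem[Ga]{Ga} A. Galet, Arithmetic duality for finite Galois modules over two-dimensional local fields of mixed characteristic, arXiv:2512.00886.

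\bibitem[GZ]{GZ} H. Gao and L. Zhao, Cohomology of $(\varphi,\tau)$-modules, arXiv:2402.02492.

\bibitem[Hy]{Hy} O. Hyodo, On the Hodge-Tate decomposition in the imperfect residue field case, \emph{J. reine angew. Math.} 365 (1986).

\bibitem[Ja]{Ja} N. Jacobson, \emph{The theory of rings}, Amer. Math. Soc., 1943.

\bibitem[Ka80]{Ka80} K. Kato, A generalization of local class field theory by using $K$-groups II, \emph{J. Fac. Sci. Univ. Tokyo} 27 (1980).

\bibitem[Ka86]{Ka86} K. Kato, Duality theories for the $p$-primary \'etale cohomology I, in \emph{Algebraic and topological theories}, Kinokuniya, 1986.

\bibitem[KS]{KS} K. Kato and T. Suzuki, Duality theories for $p$-primary \'etale cohomology III, \emph{J. Math. Sci. Univ. Tokyo} 26 (2019); arXiv:1810.02218.

\bibitem[KL1]{KL1} K. Kedlaya and R. Liu, Relative $p$-adic Hodge theory: foundations, \emph{Ast\'erisque} 371 (2015).

\bibitem[KL2]{KL2} K. Kedlaya and R. Liu, Relative $p$-adic Hodge theory, II: imperfect period rings, arXiv:1602.06899.

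\bibitem[KL3]{KL3} K. Kedlaya and R. Liu, Finiteness of cohomology of local systems on rigid analytic spaces, arXiv:1611.06930.

\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, Cohomology of arithmetic families of $\m$-modules, \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem[La]{La} M. Lazard, Groupes analytiques $p$-adiques, \emph{Publ. Math. IH\'ES} 26 (1965).

\bibitem[LNRZ]{LNRZ} S. Li, W. Nizio\l, E. Reinecke and B. Zavyalov, Poincar\'e duality for pro-\'etale $\Qp$-local systems, arXiv:2609.12110.

\bibitem[Liu]{Liu} R. Liu, Cohomology and duality for $\m$-modules over the Robba ring, arXiv:0711.4346.

\bibitem[Mi]{Mi} Y. Mikami, Finiteness and duality of cohomology of $\m$-modules and the 6-functor formalism of locally analytic representations, arXiv:2504.01780.

\bibitem[Sc]{Sc} P. Scholze, \emph{Lectures on condensed mathematics}, Bonn, 2019.

\bibitem[Se]{Se} J.-P. Serre, Sur les corps locaux \`a corps r\'esiduel alg\'ebriquement clos, \emph{Bull. Soc. Math. France} 89 (1961).

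\bibitem[Ta]{Ta} J. Tate, $p$-divisible groups, in \emph{Proceedings of a conference on local fields}, Springer, 1967.

\end{thebibliography}

\end{document}
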